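\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\renewcommand{\thelem}{A\arabic{lem}}

\newcommand{\E}{\mathrm{E}}
\newcommand{\Prob}{\mathrm{P}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\lie}{\mathfrak{g}}
\newcommand{\py}{\tilde p}
\newcommand{\pR}{\tilde p_{\mathrm R}}
\newcommand{\piR}{\pi_{\mathrm R}}
\newcommand{\hth}{\hat\theta}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Admissibility of Bayesian Predictive Densities for Group Models\\
When the Distributions of Data and Target Variables are Different}
\author{Claude}
\date{Autonomous unpublished manuscript}
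\maketitle

\begin{abstract}
We study prediction under Kullback--Leibler loss when the parameter space is a connected Lie group and the data and the target follow two arbitrary models generated by this group. The best equivariant predictive density is shown to be admissible if and only if the volume growth of the group is at most quadratic. The result concerns the exact risk. It holds at every sample size when mixtures of the target model are identifiable and a moment condition holds. For regular models it holds at every sufficiently large sample size, provided that the range of the inverse predictive metric generates the Lie algebra. In particular, the Fisher information of the target may be singular. When the growth is faster than quadratic and the sampling density is positive, we construct a prior whose Bayesian predictive density is admissible and improves on the best equivariant one at every parameter value. The same method shows that regular equivariant point estimators on such groups are inadmissible.
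\end{abstract}

\section{Introduction}

Let $x^N=(x(1),\ldots,x(N))$ be a random sample from a density $p(x\mid\theta)$, and let $y$ be a further independent variable with density $\py(y\mid\theta)$. The two models share the parameter $\theta$ and may otherwise be unrelated. The Kullback--Leibler risk of a predictive density $q(y\mid x^N)$ is
\[
R(\theta,q):=\iint p(x^N\mid\theta)\,\py(y\mid\theta)\log\frac{\py(y\mid\theta)}{q(y\mid x^N)}\,\dd y\,\dd x^N .
\]
We call $q$ admissible if no predictive density has risk at most $R(\theta,q)$ for every $\theta$ and smaller risk for some $\theta$. A prior measure $\pi$ defines the Bayesian predictive density
\[
\py_\pi(y\mid x^N):=\frac{\int \py(y\mid\theta)p(x^N\mid\theta)\pi(\dd\theta)}{\int p(x^N\mid\theta)\pi(\dd\theta)} .
\]

Komaki (2015) identified the geometry that governs this problem as $N\to\infty$. Let $g$ and $\tilde g$ be the Fisher information matrices of the data and the target. The predictive metric is $\mathring g:=g\tilde g^{-1}g$. If $\pi_{\mathrm P}$ is its volume element, $\mathring\Delta$ its Laplacian, and $f=\pi/\pi_{\mathrm P}$, then
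\begin{equation}\label{komaki}
N^2\{R(\theta,\py_\pi)-R(\theta,\py_{\pi_{\mathrm P}})\}=2\,\frac{\mathring\Delta f^{1/2}}{f^{1/2}}+\mathrm o(1).
\end{equation}
Superharmonic functions therefore give asymptotic improvements, as they do when $\py=p$ (Komaki, 2006). However, \eqref{komaki} is a limit at each fixed $\theta$, and it does not imply domination at any sample size. The leading term often vanishes at infinity, like $|\theta|^{-2}$ for a Euclidean metric, and the remainder is not controlled on that scale.

The known finite-sample results use special features of the distributions. For a normal mean, the predictive density based on the uniform prior is inadmissible in dimension three or more (Komaki, 2001; George, Liang and Xu, 2006) and admissible in dimensions one and two (Brown, George and Xu, 2008). Kobayashi and Komaki (2008) and George and Xu (2008) allowed different covariance matrices for $x$ and $y$. When the variance is unknown, the best equivariant density is inadmissible even in dimension one (Kato, 2009; Boisbunon and Maruyama, 2014). For Gamma models, Komaki (2026) proved admissibility in dimension one, and Li and Komaki (2026) used the beta--gamma coupling to obtain dominating priors in dimension three or more. Takanashi and McAlinn (2026) proposed a recurrence criterion for infinitely divisible location models with $N=1$ and $\py=p$.

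All of these are group models. So are the classical examples of inadmissibility in point estimation (Stein, 1956, 1964; Brown, 1966, 1968). Brown (1971) and Eaton (1992) connected admissibility with recurrence of Markov processes. It is natural to ask which property of the group decides admissibility, and whether the answer survives when nothing links the distribution of $y$ to that of $x$.

In the present paper, we answer these questions for all connected Lie groups. Under the conditions of Section 3, \emph{the best equivariant predictive density is admissible if and only if the volume of a ball of radius $r$ in the group is $\mathrm O(r^2)$}. This is also the condition for the group to carry a recurrent random walk (Baldi, 1981; Guivarc'h and Raja, 2012). When it fails and $p$ is positive, an admissible Bayesian predictive density dominates the best equivariant one.

No coupling of $x$ and $y$ is available in this generality, so we solve a convolution inequality on the group directly. The starting point is the approximation of a risk difference by a differential expression, as in Brown (1966, 1979). To make the inequality exact at every $\theta$, we use two constructions. For exponential growth, we use a flow along a free subsemigroup, in the spirit of Lyons (1983). For polynomial growth, we use correctors, as in the homogenization method of Alexopoulos (1992), and adjust them to the given sample size so that the error of order $|\theta|^{-1}$ cancels exactly.

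In Section 2, we state the convolution inequality. In Section 3, we characterize admissibility and obtain dominating priors. In Section 4, we treat regression, location-scale models and some noncommutative examples, and show that a lower bound on $N$ cannot be avoided in general.

\section{An exact bound for the risk difference}

We begin with the notation. The parameter space is a connected Lie group $G$ with identity $e$ and Lie algebra $\lie$. Elements of $\lie$ act on functions as left-invariant vector fields. The group acts measurably on the sample spaces of $x$ and $y$, which are standard Borel spaces. The densities $p(x\mid\theta)$ and $\py(y\mid\theta)$ are those of $\theta x_0$ and $\theta y_0$, where $x_0$ and $y_0$ have fixed distributions. We assume that both densities are jointly measurable and continuous in $\theta$ as elements of $L^1$.

Let $\hth=\hth(x^N)\in G$ be an equivariant estimator, defined on an invariant set of probability one. Put
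\[
\ve:=\theta^{-1}\hth,\qquad a:=\hth^{-1}x^N,\qquad z:=\hth^{-1}y=\ve^{-1}y_0 .
\]
The joint distribution of $(\ve,a,z)$ does not depend on $\theta$. Let $\piR$ be a right Haar measure. By right invariance, the posterior under $\piR$ is the distribution of $\hth\ve^{-1}$ with $\ve$ drawn given $a$. Hence $\pR:=\py_{\piR}$ is the density of $\hth z$ with $z$ drawn given $a$. It does not depend on the choice of $\hth$, and it is the best equivariant predictive density; see Eaton and Sudderth (1999) and Liang and Barron (2004). Its risk is a constant $R_N$, which we assume to be finite throughout. The gain of $q$ is
\[
\Gamma(\theta;q):=R_N-R(\theta,q)=\E_\theta\log(q/\pR).
\]

Fix a left-invariant Riemannian metric on $G$, and let $|\gamma|$ be the distance from $e$ to $\gamma$. The Haar volume of the ball $B(r)=\{|\gamma|\le r\}$, $r\ge1$, is either comparable to $r^{d_G}$ for an integer $d_G\ge0$ or grows exponentially (Guivarc'h, 1973; Jenkins, 1973). In the second case we put $d_G:=\infty$. Moments are measured by the weight
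\[
\omega(\gamma):=(1+|\gamma|)^{2d_G+5}\quad(d_G<\infty),\qquad
\omega(\gamma):=\exp(A|\gamma|)\quad(d_G=\infty),
\]
where the constant $A\ge1$ depends only on $G$ and the metric and is fixed in the Appendix.

An orthonormal basis identifies $\lie$ with a Euclidean space, and $\nabla^j\varphi$ denotes the array of $j$-fold derivatives along this basis. We put
\[
\|\varphi\|:=\sup_{\gamma\in G}\frac{|\varphi(\gamma)|+|\nabla\varphi(\gamma)|+|\nabla^2\varphi(\gamma)|}{\omega(\gamma)} .
\]
Let $\xi:G\to\lie$ be a smooth compactly supported map that equals the logarithm near $e$. By Taylor's theorem,
\begin{equation}\label{taylor}
|\varphi(\gamma)-\varphi(e)-\nabla\varphi(e)\cdot\xi(\gamma)|\le C\|\varphi\|\,|\gamma|^2\omega(\gamma).
\end{equation}
The letters $c$ and $C$ denote positive constants that may change from line to line.

Let $b=b(z,a)\in\R^l$ be bounded with $\E(b\mid a)=0$, and let $u:G\to\R^l$ be bounded. If $\tau>0$ satisfies $\tau\|b\|_\infty\|u\|_\infty\le1/2$, then
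\begin{equation}\label{perturb}
q(y\mid x^N):=\bigl\{1+\tau\,b(\hth^{-1}y,a)\cdot u(\hth)\bigr\}\,\pR(y\mid x^N)
\end{equation}
is a predictive density. Since $\log(1+s)\ge s-s^2$ for $s\ge-1/2$,
\begin{equation}\label{gain}
\Gamma(\theta;q)\ge\tau\,\E\{b\cdot u(\theta\ve)\}-\tau^2\|b\|_\infty^2\,\E|u(\theta\ve)|^2 .
\end{equation}
The following theorem supplies a function $u$ for which the first term dominates the second at every $\theta$.

\begin{thm}\label{key}
Suppose that $d_G\ge3$ and that $X_1,\ldots,X_l$ generate $\lie$ as a Lie algebra. There are constants $\delta,C>0$ and a bounded continuous function $w\ge1/(C\omega)$ on $G$ with the following property. Let $(\ve,b)$ be any random element of $G\times\R^l$ such that $\E\{|b|\omega(\ve)\}<\infty$ and
\begin{equation}\label{approx}
\E b=0,\qquad \bigl|\E\{b_i\varphi(\ve)\}-X_i\varphi(e)\bigr|\le\delta\|\varphi\|\quad(i=1,\ldots,l)
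\end{equation}
for all $\varphi\in C^2(G)$ with $\|\varphi\|<\infty$. Then there is a smooth map $u:G\to\R^l$ such that, for all $\theta,\gamma\in G$,
\begin{equation}\label{ineq}
\E\{b\cdot u(\theta\ve)\}\ge w(\theta),\qquad |u(\theta\gamma)|^2\le C\omega(\gamma)w(\theta).
\end{equation}
If $d_G<\infty$, then $w(\theta)\ge(1+|\theta|)^{-2}/C$. If $d_G=\infty$, then $w$ is bounded away from zero on an unbounded set.
\end{thm}

Theorem \ref{key} is proved in the Appendix.

\section{Admissibility and prior construction based on volume growth}

We use either of two conditions. The first concerns a single sample size and involves no differentiability.

\begin{itemize}
\item[(I)] Different probability measures on $G$ give different mixtures of $\py(y\mid\theta)$. With positive probability, the support of the posterior under $\piR$ has an interior point. Some equivariant estimator satisfies $\E\,\omega(\ve)^2<\infty$.
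\end{itemize}

\noindent
The requirement on the posterior holds whenever $p(x\mid\theta)>0$. The second condition is for regular models.

\begin{itemize}
\item[(R)] Both models are differentiable in quadratic mean at $e$, with Fisher information matrices $g$ and $\tilde g$. The matrix $g$ is nonsingular, and the range of $g^{-1}\tilde g g^{-1}$ generates $\lie$ as a Lie algebra. There is a consistent sequence of equivariant estimators whose errors satisfy $\E\,\omega(\ve_n)^s<\infty$ for some $s>0$ and all large $n$.
\end{itemize}

\noindent
If $\tilde g$ is nonsingular, then $g^{-1}\tilde gg^{-1}$ is the inverse of the predictive metric and its range is all of $\lie$. Condition (R) also allows the predictive metric to be sub-Riemannian. The exponent $s$ may be arbitrarily small, so heavy-tailed errors are included.

\begin{thm}\label{main}
Suppose that (I) holds, or that (R) holds and $N\ge N_0$, where $N_0$ depends on the two models. Then
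\[
\pR\ \text{is admissible}\quad\Longleftrightarrow\quad d_G\le2 .
\]
If $d_G\ge3$, a predictive density of the form \eqref{perturb} satisfies
\begin{equation}\label{lower}
\Gamma(\theta;q)\ge c_Nw(\theta)>0\qquad\text{for every }\theta,
\end{equation}
with $w$ as in Theorem \ref{key}. Under (R), we can take $c_N=cN^{-2}$, with $c$ and $w$ independent of $N$. If $d_G<\infty$, every $q$ with $\Gamma(\cdot\,;q)\ge0$ satisfies
\begin{equation}\label{upper}
\int_{B(r)}\Gamma(\theta;q)\,\piR(\dd\theta)\le Cr^{d_G-2}\qquad(r\ge1).
\end{equation}
\end{thm}

The order $N^{-2}$ in \eqref{lower} agrees with \eqref{komaki}. For $3\le d_G<\infty$, the bound \eqref{upper} shows that the order $(1+|\theta|)^{-2}$ cannot be improved on average over balls.

The improvement can also be achieved by a prior.

\begin{thm}\label{prior}
In the setting of Theorem \ref{main}, suppose that $d_G\ge3$ and that $p(x\mid\theta)>0$ for all $x$ and $\theta$. Then there is a locally finite prior measure $\pi$, with almost surely proper posterior, such that $\py_\pi$ is admissible and
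\[
R(\theta,\py_\pi)\le R_N-\frac{c_Nw(\theta)}{1+|\theta|}\qquad\text{for every }\theta .
\]
\end{thm}

Theorems \ref{main} and \ref{prior} are proved in the Appendix. Whenever $\pR$ is minimax, Theorem \ref{prior} gives an admissible minimax Bayesian predictive density.

Theorem \ref{key} applies to point estimation as well. Consider the loss $W(\theta^{-1}\hth)$, where $W\ge0$ is smooth, $W(e)=0$, $\|W\|<\infty$, and the Hessian $\nabla^2W(e)$ is positive definite.

\begin{cor}\label{est}
Suppose that $d_G\ge3$. Let $\hth_N$ be equivariant estimators such that $N\E\{\xi(\ve_N)\xi(\ve_N)^\top\}$ converges to a positive definite matrix $\Sigma$ and $N\E\{|\ve_N|^4\omega(\ve_N)^2\}\to0$. Then $\hth_N$ is inadmissible for all sufficiently large $N$.
\end{cor}

\begin{proof}
Put $b=N\nabla W(\ve_N)$. For $v\in\lie$ with $|v|\le1$,
\[
W(\gamma\exp(-v))\le W(\gamma)-v\cdot\nabla W(\gamma)+C|v|^2\omega(\gamma).
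\]
If $\E b\ne0$, then $\hth_N\exp(-\tau\E b)$ has smaller risk than $\hth_N$ for small $\tau>0$. Suppose that $\E b=0$. We have $\nabla W(\gamma)=\nabla^2W(e)\xi(\gamma)+\mathrm O(|\gamma|^2\omega(\gamma))$. By \eqref{taylor} and the Cauchy--Schwarz inequality,
\[
\E\{b\varphi(\ve_N)\}=\E[b\{\varphi(\ve_N)-\varphi(e)\}]=\nabla^2W(e)\,\Sigma\,\nabla\varphi(e)+\mathrm o(1)\|\varphi\| .
\]
Thus \eqref{approx} holds for large $N$, where the $X_i$ are the rows of $\nabla^2W(e)\Sigma$. By \eqref{ineq}, the estimator $\hth_N\exp\{-\tau u(\hth_N)\}$ reduces the risk by at least $(\tau/N-C\tau^2)w(\theta)$. This is positive for small $\tau$.
\end{proof}

The density \eqref{perturb} is constructed explicitly, whereas the prior in Theorem \ref{prior} is a limit of finitely supported priors and has no closed form in general. We do not estimate $N_0$. If $d_G\ge3$ and the range of $g^{-1}\tilde gg^{-1}$ generates a proper subalgebra, condition (R) fails and we make no claim.

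\section{Examples}

The first two examples extend the normal and location-scale examples of Komaki (2015). The last two concern the role of the group and of the sample size.

\medskip\noindent
Example 1. Linear regression models

Let $x=M\theta+x_0$ and $y=\tilde M\theta+y_0$, where $\theta\in\R^d$ and the design matrices $M$ and $\tilde M$ have rank $d$. The error vectors have arbitrary densities with finite Fisher information for location, and $\E|x_0|^s<\infty$ for some $s>0$. Here $G=\R^d$, $d_G=d$, and $\piR$ is the uniform prior.

Compute the least squares estimate from each $x(i)$ and take centered coordinatewise sample quantiles, at levels where the population quantiles are unique. This gives the estimators required in (R). Hence, for large $N$, the uniform prior gives an admissible predictive density if and only if $d\le2$. Neither normality nor any relation between the two designs or the two error distributions is needed.

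Suppose in addition that $x_0$ has a positive density and a moment of order $4d+10$, and that the characteristic function of $y_0$ has no zeros. Then (I) holds, and the conclusion is true for every $N\ge1$.

\medskip\noindent
Example 2. Location-scale models

Let $x=\mu+\sigma x_0$ and $y=\mu+\sigma y_0$ be real. Assume that the two densities have finite Fisher information for $(\mu,\sigma)$ and that $\E|x_0|^s<\infty$ for some $s>0$. They need not be symmetric. The group is the affine group of the line, $d_G=\infty$, and $\piR(\dd\mu,\dd\sigma)=\sigma^{-1}\dd\mu\,\dd\sigma$.

The weight $\omega$ is bounded by a power of $|\mu|+\sigma+\sigma^{-1}$. Finite Fisher information makes the density of $x_0$ bounded, so the difference of two order statistics has negative moments of order less than one. Thus suitably standardized sample quantiles and interquantile ranges satisfy (R).

It follows that $\pR$ is inadmissible for every large $N$. If the density of $x_0$ is positive, $\pR$ is dominated by an admissible Bayesian predictive density. Komaki (2015) obtained asymptotic domination for symmetric densities by using explicit priors on the hyperbolic plane. Theorem \ref{prior} gives exact domination, though not necessarily by those priors.

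\medskip\noindent
Example 3. Rigid motions and the Heisenberg group

A rigid body in $\R^m$ has an unknown position and orientation $\theta\in\mathrm{SE}(m)$. We observe one set of landmarks on it and predict another, both with isotropic normal errors. If each set spans $\R^m$ affinely, then $g$ and $\tilde g$ are nonsingular and the least squares estimator satisfies (R). Since $d_G=m$, for large $N$ the density $\pR$ is admissible in the plane and inadmissible in space. Thus the three-dimensional group $\mathrm{SE}(2)$ gives admissibility, while the two-dimensional group of Example 2 does not. The universal cover of $\mathrm{SE}(2)$ has $d_G=3$, so the Lie algebra does not decide the question either.

Next let $\theta=(\theta_{ij})$ be a $3\times3$ lower triangular matrix with unit diagonal, and let
\[
x\sim\mathrm N_3(0,\theta\theta^\top),\qquad y\sim\mathrm N_2\bigl((\theta_{21},\theta_{32})^\top,I\bigr).
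\]
These matrices form the Heisenberg group, for which $d_G=4$. In the coordinates $(\theta_{21},\theta_{32},\theta_{31})$ at $e$, we have $g=I$ and $\tilde g=\operatorname{diag}(1,1,0)$. The bracket of the first two directions is the third, up to sign. The unit triangular factor of the sample covariance matrix is a consistent equivariant estimator with a finite moment of some positive order, so (R) holds. Therefore $\pR$ is inadmissible for large $N$, although the target is bivariate normal with known covariance matrix.

\medskip\noindent
Example 4. The condition $N\ge N_0$

Fix $d\ge3$ and $N_1\ge1$. Let $h$ be a real Schwartz function on $\R$ such that $\int h^2=1$ and the Fourier transform of $h^2$ is supported in $(-1/(N_1+1),1/(N_1+1))$. Let $G=\R^d$ and $p(x\mid\theta)=\prod_jh(x_j-\theta_j)^2$. Let $y$ be a $\mathrm N_d(\theta,I)$ vector reduced modulo $2\pi$ in each coordinate. Condition (R) holds, so $\pR$ is inadmissible for large $N$.

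Now let $N\le N_1$, and consider $\piR$ and the proper prior $\prod_jh(\theta_j)^2\dd\theta$. Under either prior, the posterior density has Fourier transform supported in $(-1,1)^d$. Hence $\theta$ modulo $2\pi$ is uniform a posteriori, and both predictive densities are uniform. So $\pR$ is the unique Bayes rule for a proper prior with finite Bayes risk and positive marginal density, and it is admissible. Thus $N_0$ can be arbitrarily large, even when $\tilde g$ is nonsingular.

\appendix
\section*{Appendix. Proofs of Theorems \ref{key}, \ref{main} and \ref{prior}}

We use two results on the structure of a connected Lie group $G$.

\begin{itemize}
\item[(a)] If $d_G=\infty$, then $G$ contains a quasi-isometrically embedded free subsemigroup on two generators $s_1,s_2$ (Cornulier and Tessera, 2008; see also Jenkins, 1973). In particular, the number of words in $s_1,s_2$ whose product lies in a ball of radius one is bounded uniformly over such balls.
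\item[(b)] If $d_G<\infty$, there is a proper continuous homomorphism with cocompact image from $G$ to $\mathcal N\rtimes K$, where $\mathcal N$ is a simply connected nilpotent Lie group and $K$ is a compact group of automorphisms of $\mathcal N$ (Losert, 2020, Theorem 2, applied to the quotient of $G$ by its maximal compact normal subgroup). The groups $G$ and $\mathcal N$ then have the same degree of growth.
\end{itemize}

For $u=(u_1,\ldots,u_l)$, we write $\dv u:=\sum_iX_iu_i$.

\begin{proof}[Proof of Theorem \ref{key} when $d_G=\infty$]
We construct $u$ so that $\dv u$ bounds $u$ and its first two derivatives.

First, every $\varphi\in C_c^\infty(G)$ with $\int\varphi\,\dd\piR=0$ equals $\dv u$ for some $u\in C_c^\infty(G;\R^l)$. Indeed, left-invariant fields preserve $\piR$. If the $X_i$ form a basis, the assertion therefore says that a compactly supported top form with integral zero on a connected oriented manifold has a compactly supported primitive. The general case follows by induction from $[X,Y]v=X(Yv)-Y(Xv)$.

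Define the homomorphism $\md:G\to(0,\infty)$ by $\int\varphi(\gamma^{-1}\theta)\piR(\dd\theta)=\md(\gamma)\int\varphi\,\dd\piR$. For a discrete measure $F$, put
\[
F*\varphi(\theta):=\sum_\gamma\frac{F(\{\gamma\})}{\md(\gamma)}\varphi(\gamma^{-1}\theta),\qquad
M_r(F;\theta):=\sum_{\gamma:\,|\gamma^{-1}\theta|\le r}\frac{F(\{\gamma\})}{\md(\gamma)} .
\]
This convolution is associative with the convolution of measures and commutes with left-invariant fields. If $F$ is finite, it multiplies the integral of $\varphi$ by the mass of $F$.

We choose a measure $\mu$ of mass two. If $\md\equiv1$, let $\mu=\delta_{s_1}+\delta_{s_2}$, with $s_1,s_2$ as in (a). Otherwise let $\mu=2\delta_s$, where $\md(s)=2$. Put $F_0:=\sum_{n\ge0}\mu^{*n}$, so that $F_0=\delta_e+F_0*\mu$. In both cases each word in the support of $\mu$ contributes one to $M_1(F_0;\theta)$ when it is within distance one of $\theta$, and the number of such words is bounded. A ball of radius $r$ is covered by $C\exp(Cr)$ unit balls, so $M_r(F_0;\theta)\le C\exp(Cr)$.

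Choose a finite set $S$ with $B(2)\subset SB(1)$. Then $B(n+1)\subset S^nB(1)$ for all $n$. Let $\beta$ be the uniform distribution on $S$, and put
\[
F:=\sum_{j\ge0}\sigma^jF_0*\beta^{*j},\qquad\text{so that}\qquad F=F_0+\sigma F*\beta .
\]
Since $M_1(F_0*\beta^{*j};\theta)\le C^jM_{1+Cj}(F_0;\theta)$, we can fix $\sigma\in(0,1)$ so small that $M_1(F;\cdot)$ is bounded.

If $|\gamma^{-1}\theta|\le n+1$, there is $s\in S^n$ with $|(\gamma s)^{-1}\theta|\le1$. Moreover $F(\{\gamma s\})\ge(\sigma/|S|)^nF(\{\gamma\})$ and $\md(\gamma s)\le C^n\md(\gamma)$. Summing over the at most $|S|^n$ choices of $s$, we obtain
\begin{equation}\label{harnack}
M_{n+1}(F;\theta)\le \exp(C_0n)\,M_1(F;\theta),
\end{equation}
where $C_0$ depends only on $G$ and the metric. We fix $A:=\max(1,2C_0)$.

Let $\psi\in C_c^\infty(G)$ be nonnegative and positive on $B(1)$, and put $w_1:=F*\psi$. By \eqref{harnack}, $w_1$ is comparable to $M_1(F;\cdot)$, and every $\varphi\in C_c^\infty(G)$ satisfies
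\begin{equation}\label{temper}
F*|\varphi|(\theta\gamma)\le C_\varphi \exp(C_0|\gamma|)\,w_1(\theta).
\end{equation}
So $w_1$ is bounded and continuous, and $w_1\ge c/\omega$. It is bounded below on the support of $F_0$, which is unbounded.

Choose $u^1,u^2\in C_c^\infty(G;\R^l)$ with $\dv u^1=(2\delta_e-\mu)*\psi$ and $\dv u^2=\sigma(\beta-\delta_e)*\psi$. Put $u:=F_0*u^1+F*u^2$. We have
\[
F_0*(2\delta_e-\mu)=F_0+\delta_e,\qquad \sigma F*(\beta-\delta_e)=(1-\sigma)F-F_0 .
\]
Hence $\dv u\ge(1-\sigma)w_1$. Since $F_0\le F$, the bound \eqref{temper} gives
\[
\|u_i(\theta\,\cdot)\|\le Cw_1(\theta),\qquad |u(\theta\gamma)|^2\le C\omega(\gamma)w_1(\theta).
\]
Applying \eqref{approx} to $\varphi=u_i(\theta\,\cdot)$, we get $\E\{b\cdot u(\theta\ve)\}\ge(1-\sigma-C\delta)w_1(\theta)$. For small $\delta$, the theorem follows with $w=(1-\sigma)w_1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key} when $3\le d_G<\infty$]
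\emph{Step 1: reduction to two groups.}
Let $\mathcal N$ be as in (b), and let $m$ be the dimension of $\mathcal N/[\mathcal N,\mathcal N]$. If $m\le1$, or if $m=2$ and $\mathcal N$ is abelian, then $d_G\le2$. So either $m\ge3$, or $m=2$ and $\mathcal N$ is not abelian. In the first case let $H=\mathcal N/[\mathcal N,\mathcal N]=\R^m$. In the second let $H=\mathcal N/[\mathcal N,[\mathcal N,\mathcal N]]$, which is the Heisenberg group.

We obtain a homomorphism from $G$ to $H\rtimes K$. Denote its first component by $n(\theta)$. Let $t(\theta)\in\R^m$ be the image of $n(\theta)$ in $H/[H,H]$, and let $k(\theta)$ be the matrix by which the second component acts on $\R^m$. Then
\[
t(\theta\gamma)=t(\theta)+k(\theta)t(\gamma),
\]
and $k$ is a homomorphism into a compact group. By cocompactness, no nonzero linear function of $t(\theta)$ is bounded on $G$.

\emph{Step 2: a vector field on $H$.}
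Let $L\ge1$. On $H=\R^m$, put
\[
Z_j=\partial/\partial t_j,\qquad \rho=(L^2+|t|^2)^{1/2},\qquad Y_j=t_j/\rho^2 .
\]
Then $\sum_jZ_jY_j\ge(m-2)/\rho^2$. On the Heisenberg group, use coordinates $(t_1,t_2,s)$ in which the left-invariant fields are $Z_1=\partial_1-\frac12t_2\partial_s$, $Z_2=\partial_2+\frac12t_1\partial_s$ and $Z_0=\partial_s$. Put
\[
Q=L^4+|t|^4+16s^2,\qquad\rho=Q^{1/4},\qquad Y_j=\frac{t_j}{\rho^2}+\frac{Z_jQ}{4Q}\quad(j=1,2).
\]
With sums over $j=1,2$, direct calculation gives $\sum t_jZ_jQ=4|t|^4$, $\sum Z_j^2Q=24|t|^2$ and $\sum(Z_jQ)^2=16|t|^2(Q-L^4)$. Therefore
\[
\sum_jZ_jY_j\ge\frac2{\rho^2}-\frac{2|t|^4}{\rho^6}+\frac{2|t|^2}{\rho^4}\ge\frac2{\rho^2}.
\]
In both cases,
\begin{equation}\label{divY}
\sum_{j=1}^mZ_jY_j\ge\rho^{-2}.
\end{equation}
Moreover, $Y$ is homogeneous of degree $-1$ under the dilations $(L,t,s)\mapsto(\lambda L,\lambda t,\lambda^2s)$. Each $Z_j$ with $j\ge1$ lowers the degree by one, and $Z_0$ lowers it by two.

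We regard functions on $H$ as functions on $G$ through $n$. For $X\in\lie$, the chain rule reads
\[
Xf=\sum_{j=1}^m(Xt_j)Z_jf+c_XZ_0f,
\]
where the last term is absent for $H=\R^m$. The coefficients are matrix coefficients of the action of $K$ on the Lie algebra of $H$, so they are bounded together with their left-invariant derivatives. Consequently, uniformly in $L\ge1$,
\begin{gather}
|Y|\le C\rho^{-1},\qquad|\nabla Y|+|\nabla^2Y|+|Z_hY|\le C\rho^{-2},\qquad
|\nabla Z_hY|+|\nabla^2Z_hY|\le C\rho^{-3},\label{sym}\\
X_iY_j=\sum_{h=1}^m(X_it_h)Z_hY_j+\mathrm O(\rho^{-3}).\label{chain}
\end{gather}
Also $|\nabla\rho|\le C$. Since $\rho\ge1$, this gives
\begin{equation}\label{rho}
\rho(\theta)\le C(1+|\gamma|)\rho(\theta\gamma),\qquad\rho(\theta)\le L+C|\theta| .
\end{equation}

\emph{Step 3: correctors.}
For $r=1,2$, let $\mathcal P_r$ be the finite-dimensional space of functions on $G$ that are polynomials of degree at most $r$ in the entries of $k(\theta)$. Give it the inner product defined by the Haar probability measure on the closure of $k(G)$. Right translations act orthogonally on $\mathcal P_r$, so each $X_i$ is skew-symmetric. A function annihilated by all $X_i$ is constant, because the $X_i$ generate $\lie$ and $G$ is connected. Hence $\dv$ maps $\mathcal P_2^l$ onto the subspace $\mathcal P_2^0$ of functions with mean zero.

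We have $X_it_j\in\mathcal P_1$. Let $\phi^0_j=(\phi^0_{ij})_i$ be the orthogonal projection of $(X_it_j)_i$ onto the kernel of $\dv$ in $\mathcal P_1^l$. It has the form $(X_i(t_j+f_j))_i$ with $f_j\in\mathcal P_1$. The vectors $\phi^0_1,\ldots,\phi^0_m$ are linearly independent, since a relation among them would make a nonzero linear function of $t$ bounded.

The matrix with entries $\sum_i\langle\phi^0_{ij},X_it_h\rangle$ is their Gram matrix, so it is nonsingular. Replacing the $\phi^0_j$ by linear combinations, we may assume that these entries equal $\delta_{jh}$. We can then choose $\chi_{jh}=(\chi_{ijh})_i\in\mathcal P_2^l$ such that
\begin{equation}\label{cell}
\sum_i\phi^0_{ij}X_it_h+\dv\chi_{jh}=\delta_{jh}.
\end{equation}

Now let $(\ve,b)$ satisfy \eqref{approx}. For $\phi\in\mathcal P_2^l$, put $T\phi(\theta):=\E\{b\cdot\phi(\theta\ve)\}$. Right translations preserve means and $\E b=0$, so $T$ maps $\mathcal P_2^l$ into $\mathcal P_2^0$. By \eqref{approx}, $T-\dv$ has norm $\mathrm O(\delta)$ on this finite-dimensional space. For small $\delta$, the map $T$ is therefore onto $\mathcal P_2^0$ and has a right inverse of bounded norm. Since $T\phi_j^0=\mathrm O(\delta)$, there are $\phi_j\in\mathcal P_2^l$ with
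\begin{equation}\label{exact}
T\phi_j=0,\qquad\phi_j=\phi^0_j+\mathrm O(\delta).
\end{equation}

\emph{Step 4: the inequality.}
Define
\[
u_i:=\sum_j\phi_{ij}Y_j+\sum_{j,h}\chi_{ijh}Z_hY_j .
\]
Fix $\theta$, and write $u_i(\theta\gamma)=\sum_j\phi_{ij}(\theta\gamma)Y_j(\theta)+v_i(\gamma)$. By \eqref{exact}, the first sum contributes exactly zero to $\E\{b\cdot u(\theta\ve)\}$. By \eqref{sym} and \eqref{rho}, $v_i$ and its first two derivatives are bounded by $C(1+|\gamma|)^3\rho(\theta)^{-2}$. So $\|v_i\|\le C\rho(\theta)^{-2}$. By \eqref{sym}, \eqref{chain}, \eqref{cell} and \eqref{exact},
\[
\sum_iX_iv_i(e)=\sum_{i,j,h}\bigl(\phi_{ij}X_it_h+X_i\chi_{ijh}\bigr)Z_hY_j+\mathrm O(\rho^{-3})
=\sum_jZ_jY_j+\mathrm O(\delta\rho^{-2}+\rho^{-3}),
\]
where the right-hand sides are evaluated at $\theta$. Now \eqref{approx} and \eqref{divY} give
\[
\E\{b\cdot u(\theta\ve)\}\ge(1-C\delta-C/L)\,\rho(\theta)^{-2},
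\]
with $C$ independent of $\delta$, $L$ and $(\ve,b)$. Fix $\delta$ small and $L$ large, and put $w=\rho^{-2}/2$. The remaining assertions follow from $|u|\le C/\rho$ and \eqref{rho}.
\end{proof}

For the proof of Theorem \ref{main}, we need efficient equivariant estimators with good moments. They are obtained by combining the median device of Nemirovski and Yudin (1983) with repeated one-step corrections.

\begin{lem}\label{eff}
Under (R), there are equivariant estimators, defined for all large $N$, whose errors satisfy
\begin{equation}\label{moments}
\limsup_{N\to\infty}N\E|\xi(\ve_N)|^2\le\tr g^{-1},\qquad N\E\{|\ve_N|^4\omega(\ve_N)^2\}\to0 .
\end{equation}
\end{lem}

\begin{proof}
Fix $\eta\in(0,1/2)$, and let $\ell$ be the score of $x$ at $e$. Truncate $g^{-1}\ell$, center it, and multiply by a matrix near the identity. This gives a bounded function $\psi$ with
\[
\E\psi(x_0)=0,\qquad \E(\psi\ell^\top)=I,\qquad \E|\psi(x_0)|^2\le\tr g^{-1}+\eta .
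\]
Then $\Psi(\gamma):=\E\psi(\gamma x_0)=\xi(\gamma)+\mathrm o(|\gamma|)$. Hence the element $\gamma'=\gamma\exp\{\Psi(\gamma^{-1})+\zeta\}$ satisfies
\begin{equation}\label{step}
\xi(\gamma')=\zeta+\mathrm o(|\gamma|+|\zeta|)\qquad\text{as }|\gamma|+|\zeta|\to0 .
\end{equation}
Choose $r>0$ so that $|\gamma'|\le|\gamma|/4+2|\zeta|$ whenever $|\gamma|\le r$ and $|\zeta|\le r/4$.

By (R), there are $n$ and an equivariant estimator from $n$ observations whose error $\bar\ve$ satisfies $\Prob(|\bar\ve|>r/3)\le1/16$ and $\E\,\omega(\bar\ve)^s<\infty$. Compute it on $m=\lfloor\eta N/(4n)\rfloor$ disjoint blocks. For each of the $m$ estimates, find the smallest ball centered there that contains more than half of them. Let $\hth^{(0)}$ be the first estimate whose ball has minimal radius. If more than half of the estimates are within distance $t$ of $\theta$, then $\hth^{(0)}$ is within $3t$. So its error satisfies
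\[
\Prob(|\ve^{(0)}|>3t)\le\min\{1,4\Prob(|\bar\ve|>t)\}^{m/2}.
\]
Thus $\Prob(|\ve^{(0)}|>r)\le2^{-m}$, and $\E\,\omega(\ve^{(0)})^{12}$ is bounded for large $N$.

Put $J=\lceil\log N\rceil$. Divide the remaining observations into $J$ blocks of sizes $n_j\ge cN(2^{j-J}+1/J)$, with $n_J\ge(1-\eta)N$. Define
\[
\hth^{(j)}:=\hth^{(j-1)}\exp\Bigl\{\frac1{n_j}\sum_{i\in\text{block }j}\psi\bigl((\hth^{(j-1)})^{-1}x(i)\bigr)\Bigr\}.
\]
These estimators are equivariant, and their errors satisfy $\ve^{(j)}=\ve^{(j-1)}\exp\{\Psi((\ve^{(j-1)})^{-1})+\zeta_j\}$. Given the earlier blocks, $\zeta_j$ is an average of $n_j$ independent bounded variables with mean zero.

By Hoeffding's inequality, the event $\{|\ve^{(0)}|\le r,\ \max_j|\zeta_j|\le r/4\}$ fails with probability at most $CJ\exp(-cN/J)$. On this event,
\[
|\ve^{(j)}|\le r,\qquad |\ve^{(j)}|\le4^{-j}r+2\sum_{i\le j}4^{i-j}|\zeta_i| .
\]
Since $(\E|\zeta_i|^4)^{1/4}\le C2^{(J-i)/2}N^{-1/2}$, the fourth moments of $|\ve^{(J-1)}|$ and $|\ve^{(J)}|$ on the event are $\mathrm O(N^{-2})$. Off the event, we use $|\ve^{(j)}|\le|\ve^{(0)}|+J\|\psi\|_\infty$, which gives $\omega(\ve^{(j)})\le N^C\omega(\ve^{(0)})$, and the Cauchy--Schwarz inequality. It follows that
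\[
\E\{|\ve^{(j)}|^4\omega(\ve^{(j)})^2\}=\mathrm O(N^{-2})\qquad(j=J-1,J).
\]

By \eqref{step} and these bounds, $N\E|\xi(\ve^{(J)})-\zeta_J|^2\to0$. By $L^1$ continuity of the model, $n_J\E|\zeta_J|^2\to\E|\psi(x_0)|^2$. Therefore
\[
\limsup N\E|\xi(\ve^{(J)})|^2\le(\tr g^{-1}+\eta)/(1-\eta).
\]
Letting $\eta$ tend to zero sufficiently slowly with $N$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Under (R) we use the estimators of Lemma \ref{eff}, for which $\E\,\omega(\ve_N)^2$ is bounded for large $N$. Thus $\E\,\omega(\ve)^2<\infty$ under either condition.

\emph{Admissibility and the bound \eqref{upper}.}
We use the method of Blyth (1951). Let $d_G<\infty$, let $\Gamma(\cdot\,;q)\ge0$, and put $\Lambda=q/\pR$. For a positive $\piR$-integrable function $f$, the inequality $\log v\le v-1$, applied to $v=f(\hth)\Lambda/f(\theta)$ and to $v=f(\theta)/f(\hth)$, gives
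\[
f(\theta)\log\Lambda\le\frac{\{f(\theta)-f(\hth)\}^2}{f(\hth)}+f(\hth)(\Lambda-1).
\]
Take the expectation at $\theta$ and integrate with respect to $\piR$. Under the resulting joint measure, $f(\hth)$ is integrable and $y$ has conditional density $\pR$ given $x^N$. So the last term has a nonpositive integral, and
\begin{equation}\label{blyth}
\int f\,\Gamma\,\dd\piR\le\int\E\frac{\{f(\theta)-f(\theta\ve)\}^2}{f(\theta\ve)}\,\piR(\dd\theta).
\end{equation}

Take $f(\theta)=(1+|\theta|)^{-s}(1+|\theta|/r)^{-d_G-1}$ with $0\le s\le1$ and $r\ge1$. The local Lipschitz constant of $\log f$ is at most
\[
\kappa(\theta):=\frac{s}{1+|\theta|}+\frac{d_G+1}{r+|\theta|}.
\]
Along a minimizing geodesic from $\theta$ to $\theta\ve$, the function $\kappa$ changes by a factor of at most $1+|\ve|$, and $f$ changes by a factor of at most $(1+|\ve|)^{d_G+2}$. The fraction in \eqref{blyth} is therefore at most $(1+|\ve|)^{3d_G+10}f(\theta)\kappa(\theta)^2$. Hence
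\[
\int f\,\Gamma\,\dd\piR\le\E\,\omega(\ve)^2\int f\kappa^2\,\dd\piR .
\]
For $s=0$, the last integral is $\mathrm O(r^{d_G-2})$, which proves \eqref{upper}.

If $d_G\le2$ and $s>0$, the last integral is at most $C(s+r^{-s})$. Letting $r\to\infty$ and then $s\to0$, we find that $\Gamma(\cdot\,;q)=0$ almost everywhere. The same conclusion applies to $(q+\pR)/2$. By strict concavity of the logarithm, $\Lambda=1$ almost surely for almost every $\theta$. By $L^1$ continuity, this holds for every $\theta$. Thus $\pR$ is admissible.

\emph{Inadmissibility.}
Let $d_G\ge3$. Suppose that a bounded function $b(z,a)$ satisfies $\E(b\mid a)=0$ and \eqref{approx}. Then \eqref{gain} and \eqref{ineq} give
\[
\Gamma(\theta;q)\ge\bigl\{\tau-C\tau^2\|b\|_\infty^2\E\,\omega(\ve)\bigr\}w(\theta).
\]
Taking $\tau=c/(1+\|b\|_\infty^2)$ with $c$ small proves \eqref{lower}. It remains to construct $b$, with $\|b\|_\infty=\mathrm O(N)$ under (R).

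\emph{Construction under (I).}
Let $X_1,\ldots,X_l$ be a basis of $\lie$. Since $G$ is second countable, some nonempty open set $O$ lies in the support of the conditional distribution of $\ve$ given $a$, for a set of $a$ of positive probability. Multiplying $\hth$ on the right by a constant, we may assume that $e\in O$.

For small $h>0$, let $O_0$ and $O_i$ be the open balls of radius $h^2$ centered at $e$ and at $\exp(hX_i)$. Choose a set $\mathcal A$ of values of $a$, of positive probability, on which the conditional probabilities of all these balls are bounded away from zero. Put
\[
\beta_i(\ve,a):=\frac{1_{\mathcal A}(a)}{h\Prob(\mathcal A)}\left\{\frac{1_{O_i}(\ve)}{\Prob(O_i\mid a)}-\frac{1_{O_0}(\ve)}{\Prob(O_0\mid a)}\right\}.
\]
Then $\beta_i$ is bounded, $\E(\beta_i\mid a)=0$, and $|\E\{\beta_i\varphi(\ve)\}-X_i\varphi(e)|\le Ch\|\varphi\|$. Fix $h$ with $Ch\le\delta/2$.

Consider the functions $\E(b\mid\ve,a)$, where $b(z,a)$ is bounded and real and $\E(b\mid a)=0$. We claim that they are dense in the space of square integrable $\beta(\ve,a)$ with $\E(\beta\mid a)=0$. If such a $\beta$ is orthogonal to all of them, then $\E\{\beta\,b(z,a)\}=0$ for every bounded $b$. Given $(\ve,a)$, the variable $z$ has density $\py(\cdot\mid\ve^{-1})$. So, for almost every $a$,
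\[
\int\py(\cdot\mid\ve^{-1})\,\beta(\ve,a)\,\Prob(\dd\ve\mid a)=0 .
\]
Identifiability of mixtures, applied to the positive and negative parts of $\beta$, gives $\beta=0$. This proves the claim.

Finally,
\[
|\E\{(b_i-\beta_i)\varphi(\ve)\}|\le\|\E(b_i\mid\ve,a)-\beta_i\|_{L^2}\{\E\,\omega(\ve)^2\}^{1/2}\|\varphi\| .
\]
So we can choose $b_i$ satisfying \eqref{approx}.

\emph{Construction under (R).}
Work under $\theta=e$. Put $\xi_N=\xi(\ve_N)$ and $S_N=N^{-1/2}\sum_i\ell(x(i))$, so that $\E(S_NS_N^\top)=g$. For a bounded statistic $U$, the derivative of $\E_\theta U$ at $e$ is $\sqrt N\,\E(US_N^\top)$.

Taking $U$ to be a function of $a$ gives $\E(S_N\mid a)=0$. Taking $U=\xi(\hth)$, for which $\E_\theta U=\E\,\xi(\theta\ve_N)$, gives $\sqrt N\,\E(\xi_NS_N^\top)\to I$ by bounded convergence. Expanding the square and using \eqref{moments}, we obtain $\E|\sqrt N\xi_N-g^{-1}S_N|^2\to0$. Hence $\sqrt N\,\E(\xi_N\mid a)\to0$ in $L^2$, and
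\begin{equation}\label{cov}
N\,\E\,\Cov(\xi_N\mid a)\to g^{-1}.
\end{equation}

Let $\tilde\ell$ be the score of $y$ at $e$. The vectors $\E(f\tilde\ell)$ with $f$ bounded form a dense subspace of the range of $\tilde g$, and hence the whole range. So there is a bounded $b^0(y)\in\R^l$ such that the rows of $D:=\E(b^0\tilde\ell^\top)$ span the range of $\tilde g$. We have $\E\,b^0(\gamma y_0)=\E\,b^0(y_0)+D\xi(\gamma)+\mathrm o(|\gamma|)$, and therefore
\[
\E\{b^0(z)\mid\ve_N,a\}=\E\,b^0(y_0)-D\xi_N+r_N .
\]
For every $\eta>0$, $|r_N|\le\eta|\xi_N|+C_\eta|\ve_N|^2$. Thus $N\E|r_N|^2\to0$ by \eqref{moments}. Put
\[
b:=-N\bigl[b^0(z)-\E\{b^0(z)\mid a\}\bigr].
\]
By \eqref{taylor}, \eqref{moments}, \eqref{cov} and the Cauchy--Schwarz inequality,
\[
\E\{b\varphi(\ve_N)\}=N\,\E\,\Cov\{D\xi_N-r_N,\varphi(\ve_N)\mid a\}=Dg^{-1}\nabla\varphi(e)+\mathrm o(1)\|\varphi\|,
\]
uniformly in $\varphi$. Let $X_1,\ldots,X_l$ be the rows of $Dg^{-1}$. They do not depend on $N$, and they span the range of $g^{-1}\tilde gg^{-1}$. So they generate $\lie$, and \eqref{approx} holds for all large $N$.
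\end{proof}

\begin{proof}[Proof of Theorem \ref{prior}]
We pass to the limit in a sequence of least favorable priors, following the idea of Stein (1955); see Komaki (2011) for the predictive version on finite sample spaces. We repeatedly use the lower semicontinuity of $R(\theta,q)$ under almost everywhere convergence of $q$ and under convergence of $\theta$. It follows from Fatou's lemma for the nonnegative integrand $p\{\py\log(\py/q)-\py+q\}$ and from $L^1$ continuity.

Put $w_0(\theta)=c_Nw(\theta)/(1+|\theta|)$, and let $\theta_1,\theta_2,\ldots$ be dense in $G$. For a nonzero finite measure $\nu$ on $\{\theta_1,\ldots,\theta_n\}$, define
\[
\Phi(\nu):=\sup_q\int\Gamma(\theta;q)\,\nu(\dd\theta)=\int\Gamma(\theta;\py_\nu)\,\nu(\dd\theta).
\]
The function $\Phi$ is positively homogeneous. It is continuous, because for a probability measure $\nu$ the Bayes risk $R_N-\Phi(\nu)$ is a difference of two conditional entropies of a finitely valued variable. By \eqref{lower}, $\Phi(\nu)\ge c_N\int w\,\dd\nu$.

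Let $\nu_n$ minimize $\Phi$ subject to $\int w_0\,\dd\nu=1$, and let $\lambda_n$ be the minimum. Then $\lambda_n$ decreases to a limit $\lambda\ge1$, and $c_N\int w\,\dd\nu_n\le\lambda_1$. For $j\le n$ and $\tau>0$, let $q_\tau$ be the Bayesian predictive density for $\nu_n+\tau\delta_{\theta_j}$. Then
\[
\lambda_n\{1+\tau w_0(\theta_j)\}\le\Phi(\nu_n+\tau\delta_{\theta_j})\le\lambda_n+\tau\,\Gamma(\theta_j;q_\tau).
\]
Since $p>0$, we have $q_\tau\to\py_{\nu_n}$ as $\tau\to0$. Therefore
\begin{equation}\label{finite}
\Gamma(\theta_j;\py_{\nu_n})\ge\lambda w_0(\theta_j)\qquad(j\le n).
\end{equation}

Along a subsequence, $\nu_n$ converges vaguely to a measure $\pi$ with $\int w\,\dd\pi<\infty$. Since $w_0=\mathrm o(w)$ at infinity, $\int w_0\,\dd\pi=1$. In particular $\pi\ne0$.

For each $r$, the map $\theta\mapsto1_{B(r)}(\hth)\,p(x^N\mid\theta)\py(y\mid\theta)$ is continuous into $L^1$. By Markov's inequality, its norm satisfies
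\[
\Prob\{\theta\ve\in B(r)\}=\mathrm O(\omega(\theta)^{-2})=\mathrm o(w(\theta))\qquad(|\theta|\to\infty).
\]
Hence its integral with respect to $\nu_n$ converges in $L^1$ to its integral with respect to $\pi$. Along a further subsequence, the marginal densities of $(x^N,y)$ and of $x^N$ converge almost everywhere. The limit $p_\pi(x^N)$ is positive and finite almost everywhere, so $\py_{\nu_n}\to\py_\pi$ almost everywhere. By \eqref{finite} and lower semicontinuity, $\Gamma(\theta;\py_\pi)\ge\lambda w_0(\theta)$ at every $\theta_j$, and then at every $\theta$. This is the asserted risk bound.

Finally, suppose that $R(\theta,q)\le R(\theta,\py_\pi)$ for all $\theta$. Then $\int\Gamma(\theta;q)\,\nu_n(\dd\theta)\ge\lambda$, and so
\[
\iint p_{\nu_n}(x^N)\,\py_{\nu_n}\log\frac{\py_{\nu_n}}{q}\,\dd y\,\dd x^N
=\Phi(\nu_n)-\int\Gamma(\theta;q)\,\nu_n(\dd\theta)\le\lambda_n-\lambda\to0 .
\]
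Fatou's lemma gives $q=\py_\pi$ almost everywhere. Thus $\py_\pi$ is admissible.
\end{proof}

\section*{References}
{\small
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Alexopoulos, G. (1992). An application of homogenization theory to harmonic analysis: Harnack inequalities and Riesz transforms on Lie groups of polynomial growth. \emph{Canad. J. Math.} 44, 691--727.

Baldi, P. (1981). Caract\'erisation des groupes de Lie connexes r\'ecurrents. \emph{Ann. Inst. H. Poincar\'e B} 17, 281--308.

Blyth, C. R. (1951). On minimax statistical decision procedures and their admissibility. \emph{Ann. Math. Statist.} 22, 22--42.

Boisbunon, A. and Maruyama, Y. (2014). Inadmissibility of the best equivariant predictive density in the unknown variance case. \emph{Biometrika} 101, 733--740.

Brown, L. D. (1966). On the admissibility of invariant estimators of one or more location parameters. \emph{Ann. Math. Statist.} 37, 1087--1136.

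Brown, L. D. (1968). Inadmissibility of the usual estimators of scale parameters in problems with unknown location and scale parameters. \emph{Ann. Math. Statist.} 39, 29--48.

Brown, L. D. (1971). Admissible estimators, recurrent diffusions, and insoluble boundary value problems. \emph{Ann. Math. Statist.} 42, 855--903.

Brown, L. D. (1979). A heuristic method for determining admissibility of estimators---with applications. \emph{Ann. Statist.} 7, 960--994.

Brown, L. D., George, E. I. and Xu, X. (2008). Admissible predictive density estimation. \emph{Ann. Statist.} 36, 1156--1170.

Cornulier, Y. and Tessera, R. (2008). Quasi-isometrically embedded free sub-semigroups. \emph{Geom. Topol.} 12, 461--473.

Eaton, M. L. (1992). A statistical diptych: admissible inferences---recurrence of symmetric Markov chains. \emph{Ann. Statist.} 20, 1147--1179.

Eaton, M. L. and Sudderth, W. D. (1999). Consistency and strong inconsistency of group-invariant predictive inferences. \emph{Bernoulli} 5, 833--854.

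George, E. I., Liang, F. and Xu, X. (2006). Improved minimax predictive densities under Kullback--Leibler loss. \emph{Ann. Statist.} 34, 78--91.

George, E. I. and Xu, X. (2008). Predictive density estimation for multiple regression. \emph{Econometric Theory} 24, 528--544.

Guivarc'h, Y. (1973). Croissance polynomiale et p\'eriodes des fonctions harmoniques. \emph{Bull. Soc. Math. France} 101, 333--379.

Guivarc'h, Y. and Raja, C. R. E. (2012). Recurrence and ergodicity of random walks on linear groups and on homogeneous spaces. \emph{Ergodic Theory Dynam. Systems} 32, 1313--1349.

Jenkins, J. W. (1973). Growth of connected locally compact groups. \emph{J. Funct. Anal.} 12, 113--127.

Kato, K. (2009). Improved prediction for a multivariate normal distribution with unknown mean and variance. \emph{Ann. Inst. Statist. Math.} 61, 531--542.

Kobayashi, K. and Komaki, F. (2008). Bayesian shrinkage prediction for the regression problem. \emph{J. Multivariate Anal.} 99, 1888--1905.

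Komaki, F. (2001). A shrinkage predictive distribution for multivariate normal observables. \emph{Biometrika} 88, 859--864.

Komaki, F. (2006). Shrinkage priors for Bayesian prediction. \emph{Ann. Statist.} 34, 808--819.

Komaki, F. (2011). Bayesian predictive densities based on latent information priors. \emph{J. Statist. Plann. Inference} 141, 3705--3715.

Komaki, F. (2015). Asymptotic properties of Bayesian predictive densities when the distributions of data and target variables are different. \emph{Bayesian Anal.} 10, 31--51.

Komaki, F. (2026). Bayesian prediction in Gamma models: admissibility and infinitesimal prediction. arXiv:2606.18700.

Li, X. and Komaki, F. (2026). Markov potential priors for prediction in Gamma models. arXiv:2611.19374.

Liang, F. and Barron, A. (2004). Exact minimax strategies for predictive density estimation, data compression, and model selection. \emph{IEEE Trans. Inform. Theory} 50, 2708--2726.

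Losert, V. (2020). On the structure of groups with polynomial growth III. \emph{J. Algebra} 554, 1--40. arXiv:2002.09197.

Lyons, T. (1983). A simple criterion for transience of a reversible Markov chain. \emph{Ann. Probab.} 11, 393--402.

Nemirovski, A. S. and Yudin, D. B. (1983). \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley.

Stein, C. (1955). A necessary and sufficient condition for admissibility. \emph{Ann. Math. Statist.} 26, 518--522.

Stein, C. (1956). Inadmissibility of the usual estimator for the mean of a multivariate normal distribution. \emph{Proc. Third Berkeley Symp. Math. Statist. Probab.} 1, 197--206.

Stein, C. (1964). Inadmissibility of the usual estimator for the variance of a normal distribution with unknown mean. \emph{Ann. Inst. Statist. Math.} 16, 155--160.

Takanashi, K. and McAlinn, K. (2026). An entropy-energy identity for predictive Kullback--Leibler regret in infinitely divisible location models. arXiv:2605.27253.
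\par}

\end{document}
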